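# Descent for Mahler values and for low-complexity expansions in every algebraic base

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adamczewski and Faverjon proved that linear relations between values of one-variable Mahler functions descend to the field of definition. We prove descent for all algebraic relations in a much larger class of numbers. It contains values of multivariate Mahler functions, with no regularity or independence condition on the point. It also contains the sums $\sum a_n\alpha^n$, for any algebraic $\alpha$ with $0<|\alpha|<1$, when the digits have linear complexity or are generated by a morphism of exponential growth. This proves Cobham's conjecture on such morphisms in every algebraic base, and extends the Adamczewski–Bugeaud complexity theorem to every real algebraic base $\beta>1$.

## 1. Introduction

### 1.1. Previous results

Let $f_1,\dots,f_r$ be $q$-Mahler functions of one variable with coefficients in a number field $K$. Let $\alpha\in K$, with $0<|\alpha|<1$, be a pole of none of them. The descent theorem [AF17, Théorème 1.7] says that the $\overline{\mathbb Q}$-linear relations between the $f_i(\alpha)$ are spanned by the $K$-linear ones. In particular, each $f_i(\alpha)$ is transcendental or lies in $K$. This dichotomy applies to $\sum a_n\alpha^n$ when $(a_n)$ is automatic. The proof uses the lifting theorem [AF17, Théorème 1.4], which refines results of Nishioka and Philippon.

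The strongest related results known to me are the following.

* **One variable.** Several points and several parameters $q$ can be treated together [AF24, AF26b].
* **Several variables.** Adamczewski and Faverjon [AF26a] proved a lifting theorem at regular points. Brechler [Br] sharpened it and proved descent at regular points. The lifting theorem requires an *admissible* pair $(T,\alpha)$. Besides the conditions kept in (M) below, this means that no eigenvalue of $T$ is a root of unity and that $\alpha$ satisfies a multiplicative independence condition.
* **Special bases.** Adamczewski and Bugeaud [AB07a] proved the dichotomy for expansions of linear complexity in Pisot and Salem bases. Adamczewski, Cassaigne and Le Gonidec [ACL] proved it for morphisms of exponential growth in integer bases, as Cobham had conjectured.
* **Arbitrary algebraic bases.** The extension of Cobham's conjecture to these bases is formulated in [K+]. It is proved there for irreducible Pisot morphisms on two letters, and on more letters under the Pisot conjecture. Other results cover codings of rotations [LOW] and dendric words with pure discrete spectrum [SS]. The general criteria of [AB07b] and Nguyen [Ng] need a repetition exponent of the word to exceed a threshold that depends on the height of the base.

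### 1.2. The numbers considered

Let $\mathbf C$ denote $\mathbb C$ or some $\mathbb C_p$. An *embedding* of a number field $K$ is a homomorphism $\iota:K\to\mathbf C$. For an infinite word $\mathbf a=a_0a_1\cdots$, let $p_{\mathbf a}(N)$ be the number of its distinct factors of length $N$.

Fix an infinite set $\mathcal N$ of positive integers. A *datum over $K$* is one of the following.

**(L)** A pair $(\mathbf a,\alpha)$, where $\alpha\in K^\times$ and $\mathbf a$ is a word over a finite subset of $K$ with $p_{\mathbf a}(N)=O(N)$ for $N\in\mathcal N$.

**(E)** A pair $(\mathbf a,\alpha)$, where $\alpha\in K^\times$ and $\mathbf a$ is *morphic of exponential growth*. This means that $\mathbf a$ is the letter-by-letter image in $K$ of an infinite fixed point $\lim_k\sigma^k(c)$ of a morphism $\sigma$ on a finite alphabet. Every letter is assumed to occur in the fixed point, and the incidence matrix of $\sigma$ has spectral radius greater than $1$.

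**(M)** A triple $(T,f,\alpha)$ with $\alpha\in(K^\times)^n$. Here $T$ is a nonsingular $n\times n$ matrix of nonnegative integers having a positive eigenvector with eigenvalue $\rho>1$. It acts by $Tz=(\prod_j z_j^{T_{ij}})_i$. The series $f$ is a coordinate of a vector $\mathbf f\in K[[z_1,\dots,z_n]]^m$ satisfying
$$\mathbf f(z)=A(z)\mathbf f(Tz),\qquad A\in \mathrm{GL}_m(K(z)).\tag{1}$$

Put $A_k(z)=A(z)A(Tz)\cdots A(T^{k-1}z)$. Given an embedding $\iota$, regard $K$ as a subfield of $\mathbf C$.

A datum of type (L) or (E) *converges at $\iota$* if $|\alpha|<1$. Its *value* is $\sum a_n\alpha^n$.

A datum of type (M) *converges at $\iota$* if $\mathbf f$ converges near $0$, $T^k\alpha\to0$, and $f$ is holomorphic at $\alpha$. Here $\mathbf f$ is continued meromorphically near $\alpha$ by $A_k(z)\mathbf f(T^kz)$, with $k$ large. The *value* is $f(\alpha)$. The matrix $A$ may have poles, or fail to be invertible, at infinitely many points of the orbit.

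### 1.3. New results

**Theorem 1 (descent).** *Let $K\subset\mathbf C$ be a number field. Let $\xi_1,\dots,\xi_r$ be the values of convergent data over $K$, of any types and at any points. Then every $P\in\overline{\mathbb Q}[X_1,\dots,X_r]$ vanishing at $(\xi_1,\dots,\xi_r)$ is a $\overline{\mathbb Q}$-linear combination of polynomials over $K$ that vanish there and involve only monomials of $P$. In particular, each $\xi_i$ is transcendental or lies in $K$.*

The descent theorem of [AF17] is the case of type (M) with $T=(q)$, a common point, and linear $P$. For general $T$, Theorem 1 needs none of the regularity, independence and root-of-unity hypotheses. For type (E), it proves the conjecture formulated in [K+].

We deduce it from the fact that relations do not depend on the embedding.

**Theorem 2 (conjugation).** *Suppose that $r$ data over $K$ converge at two embeddings $\iota,\iota'$, with tuples of values $\xi,\xi'$. If $P\in K[X_1,\dots,X_r]$ and $(\iota P)(\xi)=0$, then $(\iota'P)(\xi')=0$.*

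One embedding may be complex and the other $p$-adic. This lets us say exactly when the value of a word is algebraic.

Call a word over a finite alphabet *simple* if $\liminf p_{\mathbf a}(N)/N<\infty$ or if it is morphic of exponential growth.

**Theorem 3.** *Let $\mathbf a$ be a simple word with algebraic letters, and let $\alpha\in\mathbf C$ be algebraic with $0<|\alpha|<1$. Put $x_n=\sum_{j\ge0}a_{n+j}\alpha^j$. Then $x_0$ is algebraic if and only if $x_n=x_m$ for some $n<m$.*

**Corollary 4.**

1. *Let $\beta>1$ be any real algebraic number, and let $x\in[0,1]$ be algebraic. If the greedy $\beta$-expansion of $x$ is not eventually periodic, then its complexity satisfies $p(N)/N\to\infty$, and it is not morphic of exponential growth.*
2. *Let $\beta\in\mathbb C$, with $|\beta|>1$, be algebraic but not an algebraic integer, for instance $\beta=3/2$. Then $\sum a_n\beta^{-n}$ is transcendental for every simple word over $\{0,1\}$ that is not eventually periodic.*

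The lifting theorem also extends to points that are not admissible.

**Theorem 5 (lifting).** *Let $T,\mathbf f,A,\alpha$ be as in (M), over $K\subset\mathbf C$, with $\mathbf f$ convergent near $0$ and $T^k\alpha\to0$. Suppose that $A$ is defined and invertible at every $T^k\alpha$. There is a subtorus $H_\alpha\subset\mathbb G_m^n$, depending only on $(T,\alpha)$ and of the same dimension as the Zariski closure of the orbit of $\alpha$, with the following property.*

*If $P\in\overline{\mathbb Q}[X]$ is homogeneous and $P(\mathbf f(\alpha))=0$, then there is $Q\in\overline{\mathbb Q}[z,X]$, homogeneous in $X$, such that $Q(\alpha,X)=P(X)$ and $Q(z,\mathbf f(z))=0$ for all $z\in\alpha H_\alpha$ near $\alpha$.*

Admissible pairs have Zariski dense orbits, so this contains the lifting theorems of [AF17, AF26a, Br] for convergent series. The restriction to a coset is necessary. For example, if $g(z)=\sum z^{2^k}$, the relation $g(z_1)=g(z_2)$ holds on the diagonal but not identically.

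The proofs are ineffective, and they do not cover morphisms of polynomial growth.

### 1.4. Method

At each scale $N$, we write our numbers as combinations of sparse series in $S$-units, with coefficients of logarithmic height $O(N)$. These heights are too large for a direct use of the Subspace Theorem. We therefore multiply a given relation by all monomials up to a large order and use all the resulting small linear forms together. If the number of monomials grows subexponentially, the gain exceeds the loss from the coefficients. This is Proposition 7, the main new step.

Applying the Subspace Theorem to series at $S$-unit points is an idea of Corvaja and Zannier [CZ02, CZ05]. So is the use of bases adapted to a filtration [CZ04]. No transcendence theorem from Mahler's method is used.

## 2. Tame series

### 2.1. Valued fields of sequences

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathcal N$. "Almost all $N$" means all $N$ in some member of $\mathcal U$. A sequence taking finitely many values is constant for almost all $N$.

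Let $h$ be the absolute logarithmic Weil height. Let $\mathcal K$ be the field of sequences $x=(x_N)$ in $K$ with $h(x_N)=O(N)$, where sequences that agree for almost all $N$ are identified. It contains $K$ as the constant sequences.

For a place $w$ of $K$, let $|\cdot|_w$ extend the standard absolute value of $\mathbb Q$, and put $\delta_w=[K_w:\mathbb Q_w]$. Define
$$\nu_w(x)=-\lim_{\mathcal U}\frac{\log|x_N|_w}{N}.$$
Liouville's inequality $\big|\log|y|_w\big|\le[K:\mathbb Q]h(y)$, for $y\in K^\times$, shows that this is finite for $x\neq0$. So $\nu_w$ is a real valuation on $\mathcal K$, trivial on $K$. It is ultrametric even when $w$ is archimedean.

The same formula defines $\nu$ on the ring of sequences in $\mathbf C$ with $|x_N|\le e^{O(N)}$. The quotient of this ring by the ideal $\{\nu=\infty\}$ is a valued field. Let $\Omega$ be its completion, which contains $\mathbf C$ as the constants. An embedding $\iota:K\to\mathbf C$ inducing the place $v$ makes $(\mathcal K,\nu_v)$ a valued subfield of $\Omega$.

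Below, $S$ is a finite set of places containing the archimedean ones and those induced by the embeddings under discussion. An element of $\mathcal K$ is *$S$-integral*, or an *$S$-unit*, if almost all its terms are. For an $S$-unit $u$, the product formula gives
$$\sum_{w\in S}\delta_w\nu_w(u)=0.\tag{2}$$

We use two classical theorems; see [BG, Chapter 7].

* **Subspace Theorem** (Schmidt, Schlickewei). For each $w\in S$, let $L_{w,1},\dots,L_{w,n}$ be independent linear forms over $K$ in $n$ variables, and let $\varepsilon>0$. The nonzero $S$-integral points $\mathbf x$ with $\prod_{w\in S}\prod_i|L_{w,i}(\mathbf x)|_w^{\delta_w}<e^{-\varepsilon h(\mathbf x)}$ lie in finitely many proper subspaces of $K^n$.
* **Unit equation theorem** (Evertse, van der Poorten–Schlickewei). For fixed $c_i\in K^\times$, the equation $\sum_{i=1}^n c_ix_i=0$ has, up to scaling, finitely many solutions in $S$-units with no vanishing proper subsum.

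**Lemma 6.** *Let $V\subset\mathcal K$ be the $K$-span of finitely many $S$-integral elements. For each $w\in S$, let $B_w$ be a basis of $V$. Then*
$$\sum_{w\in S}\delta_w\sum_{x\in B_w}\nu_w(x)\le0.$$

*Proof.* Take an $S$-integral basis $x_1,\dots,x_n$ of $V$, and write the elements of $B_w$ as linear forms in it. If the sum were positive, the product in the Subspace Theorem at $\mathbf x_N=(x_{1,N},\dots,x_{n,N})$ would be less than $e^{-cN}$ for some $c>0$ and almost all $N$. Since $h(\mathbf x_N)=O(N)$, a single hyperplane would contain $\mathbf x_N$ for almost all $N$. This contradicts the independence of the $x_i$. ∎

### 2.2. The key proposition

Fix an embedding $\iota$ with place $v$, and write $\nu=\nu_v$. A finite or countable family $(u_j)$ of $S$-units is *sparse at $\iota$* if
$$\sum_j e^{-\varepsilon\nu(u_j)}<\infty\quad\text{for every }\varepsilon>0.$$

**Proposition 7.** *Let $(u_j)$ be sparse at $\iota$, with all $\nu(u_j)>0$. Let $R\subset\mathcal K$ be the $K$-algebra generated by the $u_j$, and let $\widehat R$ be its closure in $\Omega$. If $y_1,\dots,y_d\in\mathcal K$ are linearly independent over $R$, then they are linearly independent over $\widehat R$.*

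*Proof.* If the family is empty, then $\widehat R=R=K$. Assume it is not. Suppose that $\sum_b y_bg_b=0$ with $g_b\in\widehat R$ and $g_1\ne0$. Put $c=\nu(g_1)\geq0$.

Multiply the $y_b$ by a sequence of common denominators of size $e^{O(N)}$, and then by a power of some $u_j$. We may thus assume that they are $S$-integral and that $\nu(y_b)\ge0$.

*Step 1: a counting function.* For real $s$, put
$$\Omega_s=\{x\in\Omega:\nu(x)>s\},\qquad R_s=R\cap\Omega_s,\qquad \ell(s)=\dim_K R/R_s.$$
The function $\ell$ is nondecreasing, vanishes for $s<0$, and has $\ell(0)=1$. The space $R/R_s$ is spanned by the monomials in the $u_j$ of valuation at most $s$. Hence, for every $\varepsilon>0$,
$$\ell(s)\le e^{\varepsilon s}\prod_j\big(1-e^{-\varepsilon\nu(u_j)}\big)^{-1}=O_\varepsilon(e^{\varepsilon s}).\tag{3}$$

Fix $t>c$. Choose monomials $m_1,\dots,m_{\ell(t)}$ whose classes form a basis of $R/R_t$. By hypothesis, the products $y_bm_i$ are linearly independent over $K$. Let $V$ be their span, of dimension $d\,\ell(t)$.

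*Step 2: $V$ has many small elements.* Let $0\le s\le t$. By density, $R/R_s=\widehat R/(\widehat R\cap\Omega_s)$. Consider the $K$-linear map
$$\Phi_s:(R/R_s)^d\to\Omega/\Omega_s,\qquad (r_b)\mapsto\sum_b y_br_b.$$
Its kernel contains the class of $(rg_1,\dots,rg_d)$ for every $r\in R$. This class is zero only if $\nu(r)>s-c$. So the kernel has dimension at least $\ell(s-c)$.

The image of $V$ in $\Omega/\Omega_s$ lies in the image of $\Phi_s$. Therefore
$$\dim(V\cap\Omega_s)\ \ge\ d\big(\ell(t)-\ell(s)\big)+\ell(s-c)\ \ge\ d\cdot\#\{i:\nu(m_i)>s\}+\ell(s-c).$$
The second inequality holds because the $m_i$ with $\nu(m_i)>s$ are independent in $R_s/R_t$.

Choose a basis $B_v$ of $V$ adapted to the finite flag formed by the spaces $V\cap\Omega_s$. Since $\nu\ge0$ on $V$ and $0\le\nu(m_i)\le t$, integration over $s$ gives
$$\sum_{x\in B_v}\nu(x)=\int_0^\infty\dim(V\cap\Omega_s)\,ds\ \ge\ d\sum_i\nu(m_i)+\int_0^{t-c}\ell(s)\,ds.\tag{4}$$

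*Step 3: the Subspace Theorem.* For $w\in S\setminus\{v\}$, take $B_w=\{y_bm_i\}$. Then
$$\sum_{x\in B_w}\nu_w(x)=d\sum_i\nu_w(m_i)+\ell(t)\sum_b\nu_w(y_b).$$
Insert this and (4) in Lemma 6. The terms involving the $m_i$ cancel by (2). We obtain a constant $\kappa>0$, independent of $t$, such that
$$\int_0^{t-c}\ell(s)\,ds\le\kappa\,\ell(t).$$
For $t\ge c+2\kappa$, the left side is at least $2\kappa\,\ell(t-c-2\kappa)$. Hence $\ell(t)\ge2\,\ell(t-c-2\kappa)$. So $\ell$ grows exponentially, contradicting (3). ∎

The next lemma is a form of the vanishing theorem of [CZ05].

**Lemma 8.** *Let $(u_j)$ be sparse at $\iota$, let $c_j\in K$, and suppose that $\sum c_ju_j=0$ in $\Omega$. Group the indices according to the class of $u_j$ modulo $K^\times$. Then each group is finite, and the sum over each group is zero in $\mathcal K$.*

*Proof.* Proportional elements have equal valuations, so the groups are finite. Suppose that some group has nonzero sum. After collecting terms, we may assume that the $u_j$ are pairwise nonproportional and that all $c_j\ne0$.

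The $u_j$ are then linearly independent over $K$. Indeed, a minimal relation would have no vanishing proper subsum for almost all $N$. The unit equation theorem would make the ratios of its terms constant.

Apply Lemma 6 to the span of $u_1,\dots,u_r$. Use the basis $u_1,\dots,u_r$ at every place, except that at $v$ we replace $u_1$ by $\sum_{j\le r}c_ju_j$. By (2), we get $\nu(\sum_{j\le r}c_ju_j)\le\nu(u_1)$. This holds for every $r$, so the full sum is nonzero, a contradiction. ∎

### 2.3. Changing the embedding

A *series* is a formal expression $E=\sum_j\eta_ju_j$, in which the $u_j$ are $S$-units of $\mathcal K$ and the $\eta_j$ lie in a finite-dimensional $K$-subspace of $\mathcal K$. It is *tame at $\iota$* if $(u_j)$ is sparse at $\iota$.

The valuations $\nu(\eta_j)$ are bounded below, so a tame series has a sum $E_\iota\in\Omega$, independent of the order of its terms. Sums and products of tame series are tame, and $E\mapsto E_\iota$ respects these operations.

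**Proposition 9.** *If $E$ is tame at $\iota$ and at $\iota'$, and $E_\iota=0$, then $E_{\iota'}=0$.*

*Proof.* Let $\nu$ be the valuation attached to $\iota$. Only finitely many terms have $\nu(u_j)\le0$. Rewrite each of them as $(\eta_ju_j)\cdot1$. Let $R$ be the $K$-algebra generated by the other $u_j$.

Choose a maximal $R$-independent subfamily $y_1,\dots,y_d$ of a $K$-basis of the span of the $\eta_j$. There are then a nonzero $D\in R$ and a finite-dimensional $K$-subspace $W\subset R$ such that
$$D\eta_j=\sum_b y_br_{b,j},\qquad r_{b,j}\in W,$$
for all $j$. Thus $DE=\sum_b y_bG_b$ at both embeddings, where $G_b=\sum_j r_{b,j}u_j$.

The space $W$ lies in the span of finitely many $S$-units. So each $G_b$ expands as a series with coefficients in $K$, tame at both embeddings. Its sum at $\iota$ belongs to $\widehat R$.

Proposition 7 gives $(G_b)_\iota=0$. By Lemma 8, the terms of $G_b$ cancel in finite groups in $\mathcal K$. Hence $(G_b)_{\iota'}=0$, and so $E_{\iota'}=0$. ∎

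The next two sections prove the following.

**Proposition 10.** *If a datum converges at $\iota$ and $\iota'$, there is a single series, tame at both, whose sum at each embedding is the value of the datum there.*

## 3. Words

Let $\Lambda$ be a positive integer. A word $\mathbf a$ is *$\Lambda$-structured at scale $N$* if it is a concatenation $B_0B_1\cdots$ of nonempty blocks such that:

* each block has length at most $\Lambda N$;
* each block is a power of a word from a list of at most $\Lambda$ words;
* for every real $t\ge1$, at most $\Lambda t^2$ blocks start at positions $\le tN$.

**Lemma 11.** *For a word of type (L) or (E), there is $\Lambda$ such that the word is $\Lambda$-structured at every large scale $N\in\mathcal N$.*

*Proof for type (E).* Write $\mathbf a=\tau(\mathbf c)$, where $\mathbf c=c_0c_1\cdots=\lim\sigma^k(c_0)$. Let $\rho>1$ be the spectral radius, and let $L_k$ be the largest length of the image of a letter under $\sigma^k$.

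The Jordan form gives $L_k\asymp(k+1)^s\rho^k$ for some $s\ge0$. All letters occur in some fixed $\sigma^{r_0}(c_0)$, so $L_k\le|\sigma^{k+r_0}(c_0)|\le L_{r_0}|\sigma^k(c_0)|$. Hence $|\sigma^k(c_0)|\asymp L_k$.

Given $N$, choose $k$ with $L_k\asymp N$. Take as blocks the nonempty words among $\tau\sigma^k(c_j)$, $j\ge0$. The first two conditions are clear.

The words with $j<|\sigma^r(c_0)|$ cover a prefix of length $|\sigma^{k+r}(c_0)|\gg\rho^rN$. This exceeds $tN$ for some $r$ with $\rho^r\asymp t$. So the number of blocks starting at positions $\le tN$ is $O((r+1)^s\rho^r)=O(t^2)$.

*Proof for type (L).* The eventually periodic case is immediate, so we exclude it. We use the standard cutting of the Rauzy graph at special factors.

Write $p=p_{\mathbf a}$, and let $p(N)\le cN$ on $\mathcal N$, with $c$ an integer. There is $m$ with $N/2\le m<N$ and $p(m+1)-p(m)\le3c$. Put $X(i)=a_i\cdots a_{i+m-1}$.

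Call a factor of length $m$ *marked* if it is $X(0)$ or has at least two one-letter extensions to the right. The marked factors have at most $D=6c+1$ such extensions in total. Call a position $i$ marked if $X(i)$ is.

If $X(i)=X(j)$ with $i<j$ and no marked position in $[i,j)$, then $\mathbf a$ is eventually periodic. So each marked position $i$ is followed by a next marked position $i'\le i+p(m)+1$. Call $a_i\cdots a_{i'-1}$ a *link*. It is determined by $a_i\cdots a_{i+m}$, because unmarked factors extend uniquely. Thus there are at most $D$ links, each of length $O(N)$.

Suppose that $X(i)=X(j)$ and $0<j-i\le m/2$. Then $j-i$ is a period of $X(i)$. By the Fine–Wilf theorem, the least period $q$ of $X(i)$ divides $j-i$. So $a_i\cdots a_{j-1}$ is a power of the prefix of $X(i)$ of length $q$, a word that depends only on $X(i)$.

Now put $i_0=0$. Given the marked position $i_r$, let $i_r'$ be the last position in $[i_r,i_r+m/2]$ with $X(i_r')=X(i_r)$. Let $i_{r+1}$ be the next marked position after $i_r'$. Cut $\mathbf a$ at all the $i_r$ and $i_r'$. Each block has length $O(N)$, and is a link or a power of one of at most $D$ further words.

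If $r<s$ and $X(i_r)=X(i_s)$, then $i_s>i_r+m/2$ by the choice of $i_r'$. There are at most $D$ marked factors, so $i_{r+D}>i_r+N/4$ for every $r$. Hence $O(t)$ blocks start at positions $\le tN$. ∎

*Proof of Proposition 10 for types (L) and (E).* For a nonempty word $W=w_0\cdots w_{l-1}$, put
$$Y(W)=\frac{w_0+w_1\alpha+\dots+w_{l-1}\alpha^{l-1}}{1-\alpha^l}\in K.$$
The alphabet is finite, so estimating at each place gives $h(Y(W))=O(l)$. A block that is a power of $W$ and occupies the positions $[e,e')$ contributes $Y(W)(\alpha^e-\alpha^{e'})$ to $\sum a_n\alpha^n$.

Let $W_{N,1},\dots,W_{N,\Lambda}$ list the words used at scale $N$, with repetitions if necessary. Then $y_b=(Y(W_{N,b}))_N$ belongs to $\mathcal K$. For each fixed $j$, there is an index $b(j)$ such that the block $B_j$ is a power of $W_{N,b(j)}$ for almost all $N$.

Let $e_{N,j}$ be the starting position of that block. Then $e_{N,j}\le\Lambda jN$, and $e_{N,j}\ge N\sqrt{j/\Lambda}$ for $j\ge\Lambda$. So $u_j=(\alpha^{e_{N,j}})_N$ is an $S$-unit of $\mathcal K$, for a suitable fixed $S$. At any embedding with $|\alpha|<1$, we have $\nu(u_j)\gg\sqrt j$ for $j\geq\Lambda$. Therefore
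$$E=\sum_{j\ge0}\big(y_{b(j)}u_j-y_{b(j)}u_{j+1}\big)$$
is tame there.

For almost all $N$, the sum over $j<J$ differs from $\sum a_n\alpha^n$ by $O(|\alpha|^{e_{N,J}})$. This difference has valuation at least $\nu(u_J)$, which tends to infinity. So the sum of $E$ is the constant $\sum a_n\alpha^n$. ∎

## 4. Mahler functions

Let $(T,f,\alpha)$ be a convergent datum of type (M). Let $\Delta=\{\max_i|z_i|<r_0\}$, with $r_0<1$, be a polydisc on which $\mathbf f$ converges. It is stable under $T$, since no row of $T$ is zero.

Comparison with the positive eigenvector shows that the entries of $T^k$ are $O(\rho^k)$ and that its row sums are $\gg\rho^k$. Hence, for $\beta\in\Delta\cap(K^\times)^n$,
$$h(T^k\beta)=O(\rho^k),\qquad \log\max_i|(T^k\beta)_i|\le-c\rho^k\quad\text{for some }c>0.\tag{5}$$

### 4.1. The orbit closure

We use two more known theorems, both in characteristic zero.

* **Bell–Ghioca–Tucker** [BGT]. For an étale self-map of a quasiprojective variety, the times at which an orbit meets a closed subvariety form a union of a finite set and finitely many arithmetic progressions.
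* **Laurent** [La]. The Zariski closure of a subset of a finitely generated subgroup of $\mathbb G_m^n$ is a finite union of cosets of subtori.

**Lemma 12.** *There are integers $a\ge0$, $b\ge1$ and a coset $Z$ of a subtorus $H$ with the following properties. All the points $T^{a+bk}\alpha$, $k\ge0$, lie in $Z$, and $T^bZ\subset Z$. Any polynomial vanishing at $T^{a+bk}\alpha$ for infinitely many $k$ vanishes on $Z$.*

*Proof.* Among the Zariski closures in $\mathbb G_m^n$ of the sets $\{T^{a+bk}\alpha:k\ge0\}$, choose a minimal one, $Z$. Clearly $T^bZ\subset Z$.

The map $T$ is étale. So a closed set containing $T^{a+bk}\alpha$ for infinitely many $k$ contains these points for all $k$ in some progression. By minimality it contains $Z$. Applying this to the components of $Z$ shows that $Z$ is irreducible. Laurent's theorem then shows that it is a coset. ∎

Increase $a$ by a multiple of $b$ so that $\beta=T^a\alpha$ lies in the polydisc $\Delta$ at each embedding considered. Then $Z=\beta H$. Choose an isomorphism
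$$\psi:\mathbb G_m^r\to Z,\qquad \psi(t)=(\beta_1t^{\chi_1},\dots,\beta_nt^{\chi_n}),\qquad\chi_i\in\mathbb Z^r.$$
Then $T^b\circ\psi=\psi\circ\phi$, where $\phi$ is a monomial map with nonsingular integer matrix, followed by translation by a $K$-point. Put $t_k=\phi^k(1)$, so that $\psi(t_k)=T^{bk}\beta$.

For large $k$, we have $|t_k^{\chi_i}|<1$ for all $i$. So some real linear form is positive on every $\chi_i$. It follows that, for $g\in K[[z]]$, each coefficient of the formal Laurent series $g\circ\psi$ is a finite sum and lies in $K$. If $g$ converges on $\Delta$, this series converges absolutely on the open set $\psi^{-1}(\Delta)$, which contains $1$ and is stable under $\phi$.

### 4.2. Proof of Proposition 10 for type (M)

Let $\theta^\mu$ denote a monomial in the derivations $\theta_i=z_i\,\partial/\partial z_i$. We remove poles by differentiation, as in [BBC] and [AF17].

Let $q$ be a nonzero Laurent polynomial, and let $F$ be holomorphic at a point $x$ of the torus. Choose $\mu$ of least order with $\theta^\mu q(x)\ne0$. The Leibniz rule gives
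$$F(x)=\frac{\theta^\mu(qF)(x)}{\theta^\mu q(x)}.\tag{6}$$

*Step 1: moving to $\beta$.* Near $\alpha$ we have $q(z)f(z)=\sum_jq_j(z)f_j(T^az)$, with polynomials over $K$ and $q\ne0$. By (6), $f(\alpha)=g(\beta)$, where $g$ is a $K$-linear combination of finitely many derivatives $\theta^\mu f_j$.

*Step 2: an equation on $Z$.* For every $e$, the $K(z)$-span of the $\theta^\mu f_j$ with $|\mu|\le e$ is stable under composition with $T$. This follows from $\mathbf f\circ T=A^{-1}\mathbf f$, from the chain rule $\theta_j(F\circ T)=\sum_iT_{ij}(\theta_iF)\circ T$, and from $\det T\neq0$. So there is a nontrivial relation
$$\sum_jp_j\cdot(g\circ T^{bj})=0,\qquad p_j\in K[z].$$

Choose $\mu$ of least order such that some $\theta^\mu p_j$ is not identically zero on $Z$. Apply $\theta^\mu$ and compose with $\psi$. The terms containing lower derivatives of the $p_j$ vanish. With $G=g\circ\psi$, we obtain a nontrivial relation of formal Laurent series
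$$\sum_{j=0}^sq_j\cdot(G\circ\phi^j)=0,\qquad q_j\in K[t^{\pm1}].\tag{7}$$

Take such a relation with $s$ minimal. We show by a standard argument that $q_0\ne0$. The exponents of the monomials $t^\chi\circ\phi$ form a subgroup of finite index in $\mathbb Z^r$. Let $\gamma$ run over representatives of its cosets, and write $q_j=\sum_\gamma t^\gamma(q_{j,\gamma}\circ\phi)$. If $q_0=0$, separating the exponents in (7) by cosets gives
$$\sum_{j=1}^sq_{j,\gamma}\cdot(G\circ\phi^{j-1})=0\quad\text{for every }\gamma.$$
One of these relations is nontrivial, contradicting minimality.

Adding a zero term if necessary, assume $s\ge1$. The column vector $\mathbf G=(G\circ\phi^j)_{0\le j<s}$ then satisfies
$$\mathbf G=B\cdot(\mathbf G\circ\phi),\tag{8}$$
where $B$ has entries in $K[t^{\pm1},1/q_0]$. We do not need $B$ to be invertible.

*Step 3: passing the remaining poles.* By Lemma 12, there is $k_0$ with $q_0(t_k)\ne0$ for all $k\ge k_0$. Iterate (8) $k_0$ times, clear denominators, and apply (6) in the variables $t$ at the point $1$. This gives
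$$f(\alpha)=G(1)=\lambda\,\mathbf F(t_{k_0}).$$
Here $\lambda$ is a row vector over $K$, and $\mathbf F$ lists all derivatives of the entries of $\mathbf G$ up to some fixed order, with respect to the derivations $t_i\,\partial/\partial t_i$.

Differentiating (8) gives $\mathbf F=B'\cdot(\mathbf F\circ\phi)$, where $B'$ again has entries in $K[t^{\pm1},1/q_0]$. In particular, no new poles appear. Each entry of $\mathbf F$ has the form $F_i\circ\psi$, with $F_i\in K[[z]]$ convergent on $\Delta$. Hence, for $k\ge k_0$,
$$f(\alpha)=\sum_iY_{k,i}\,F_i(T^{bk}\beta),\qquad (Y_{k,i})_i=\lambda B'(t_{k_0})\cdots B'(t_{k-1}).\tag{9}$$

By (5), the matrix $B'(t_j)$, viewed as an affine point, has height $O(\rho^{bj})$. This height is subadditive under matrix products, up to a constant per factor. Since $\rho>1$, we get $h(Y_{k,i})=O(\rho^{bk})$.

*Step 4: the series.* For large $N$, let $k_N$ be the largest $k$ with $\rho^{bk}\le N$. Put
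$$\mathbf u=(u_1,\dots,u_n)=(T^{bk_N}\beta)_N,\qquad y_i=(Y_{k_N,i})_N.\tag{10}$$
The $y_i$ lie in $\mathcal K$. By (5), the $u_i$ are $S$-units of $\mathcal K$ of positive valuation, for a suitable $S$. Writing $F_i=\sum_\mu F_{i,\mu}z^\mu$, we see that
$$E=\sum_{\mu\in\mathbb N^n}\Big(\sum_iF_{i,\mu}y_i\Big)\mathbf u^\mu$$
is tame. The terms of degree at least $J$ in $F_i(z)$ have sum $O(\max_l|z_l|^J)$ near $0$. So (9) shows that the sum of $E$ is $f(\alpha)$.

Once $a$ is fixed, every choice above is algebraic over $K$ and does not depend on the embedding. The same series therefore works at $\iota$ and $\iota'$. ∎

## 5. Proofs of the main results

**Proof of Theorem 2.** Let $E_1,\dots,E_r$ be the series given by Proposition 10. The series $P(E_1,\dots,E_r)$ is tame at both embeddings. Its sums are the constants $(\iota P)(\xi)$ and $(\iota'P)(\xi')$. Apply Proposition 9. ∎

**Proof of Theorem 1.** Let $L\subset\mathbf C$ be a finite Galois extension of $K$ containing the coefficients of $P$. View each $\tau\in\mathrm{Gal}(L/K)$ as an embedding of $L$ in $\mathbf C$. The data are defined over $K$, so they converge at $\tau$ with the same values $\xi$. Theorem 2, applied over $L$, gives $(\tau P)(\xi)=0$.

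Let $(\omega_i)$ and $(\omega_i^*)$ be bases of $L/K$ that are dual for the trace. Then
$$P=\sum_i\omega_i^*\,\mathrm{Tr}_{L/K}(\omega_iP).$$
Each trace is a polynomial over $K$ that vanishes at $\xi$ and involves only monomials of $P$. If $\xi_i$ is algebraic, taking $P=X_i-\xi_i$ shows that $\xi_i\in K$. ∎

**Proof of Theorem 3.** Let $K$ be generated by $\alpha$ and the letters. Choose $\mathcal N$ so that $(\mathbf a,\alpha)$ is a datum. We have
$$x_n=\alpha^{-n}x_0-\sum_{j<n}a_j\alpha^{j-n}.\tag{11}$$
If $x_n=x_m$ with $n<m$, this gives $x_0\in K$.

Conversely, suppose that $x_0$ is algebraic. By Theorem 1 and (11), all the $x_n$ lie in $K$. We bound them at each place $w$.

* If $|\alpha|_w<1$, Theorem 2 shows that $\sum a_j\alpha^j$ also converges to $x_0$ in $K_w$. Hence
$$x_n=\sum_{j\ge0}a_{n+j}\alpha^j\quad\text{in }K_w,\tag{12}$$
and $|x_n|_w$ is bounded.
* If $|\alpha|_w\ge1$, then (11) gives $|x_n|_w=O(n+1)$.

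Outside a fixed finite set of places, (11) also gives $|x_n|_w\le1$. Therefore $h(x_n)=O(\log(n+2))$.

Take $\Lambda$ from Lemma 11. Put $t=\Lambda^2+2$ and $\delta=1/(\Lambda t^2)$. At a large scale $N\in\mathcal N$, the blocks starting at positions $\le tN$ cover at least $tN$ positions. Those shorter than $\delta N$ cover at most $N$ positions. So at least $(t-1)/\Lambda>\Lambda$ of these blocks have length at least $\delta N$.

Two of the long blocks are powers of the same word. Let them start at $n<m\le tN$. Then
$$|x_n-x_m|=O(|\alpha|^{\delta N}),\qquad h(x_n-x_m)=O(\log N).$$
For large $N$, Liouville's inequality forces $x_n=x_m$. ∎

**Proof of Corollary 4.** Take $\alpha=1/\beta$.

(1) Put $r_0=x$, $a_n=\lfloor\beta r_n\rfloor$ and $r_{n+1}=\beta r_n-a_n$. Then $\mathbf a$ is the greedy expansion and $x_n=\beta r_n$. If $\mathbf a$ is simple, Theorem 3 gives $r_n=r_m$ for some $n<m$. So $\mathbf a$ is eventually periodic.

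(2) There is a finite place $w$ with $|\alpha|_w<1$. If the sum is algebraic, Theorem 3 and (12) give $\sum_j(a_{n+j}-a_{m+j})\alpha^j=0$ in $K_w$, for some $n<m$. The coefficients lie in $\{0,\pm1\}$, so the ultrametric inequality forces them all to vanish. Thus $\mathbf a$ is eventually periodic. ∎

**Proof of Theorem 5.** Use the notation of §4.1, and let $H_\alpha$ be the identity component of the preimage of $H$ under $T^a$. It is unchanged when $a$ is increased by a multiple of $b$. The orbit closure is the union of a finite set and the cosets $T^jZ$ with $0\le j<b$. So its dimension is $\dim H=\dim H_\alpha$.

Enlarge $K$ to contain the coefficients of $P$. The monomials of degree $\deg P$ in $\mathbf f$ satisfy a symmetric power of (1), whose matrix is again defined and invertible along the orbit. We may therefore assume that $P$ is linear, given by a row vector $\lambda$.

Take $k_N$ and $\mathbf u$ as in (10). Put $R=K[\mathbf u]$ and $\eta=(\lambda A_{a+bk_N}(\alpha))_N$. The height estimate following (9) shows that $\eta\in\mathcal K^m$. By (1), $\eta\,\mathbf f(\mathbf u)=0$ in $\Omega$.

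Choose a maximal $R$-independent family $y_1,\dots,y_d$ among the coordinates of $\eta$. There are a nonzero $D\in R$ and row vectors $w_i\in K[z]^m$ with
$$D\eta=\sum_iy_i\,w_i(\mathbf u).\tag{13}$$
Proposition 7 gives $(w_i\mathbf f)(\mathbf u)=0$ for every $i$. By Lemma 8, the terms of the power series $w_i\mathbf f$ can be grouped into polynomials vanishing at $\mathbf u$. Each of these polynomials vanishes at $T^{bk}\beta$ for infinitely many $k$, and hence on $Z$. So $w_i\mathbf f$ vanishes on $Z\cap\Delta$.

Choose $N$ for which the $N$-th terms of (13) agree and $D_N\neq0$. Put $k=a+bk_N$ and $w=D_N^{-1}\sum_iy_{i,N}w_i$. Then $w(T^k\alpha)=\lambda A_k(\alpha)$. So the row vector of rational functions
$$\widetilde w(z)=w(T^kz)A_k(z)^{-1}$$
is regular at $\alpha$, with $\widetilde w(\alpha)=\lambda$.

For $z\in\alpha H_\alpha$ near $\alpha$, we have $T^kz\in Z\cap\Delta$, and therefore
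$$\widetilde w(z)\,\mathbf f(z)=(w\mathbf f)(T^kz)=0.$$
Multiplying $\widetilde w$ by a common denominator equal to $1$ at $\alpha$ gives the coefficients of $Q$. ∎
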